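\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{{\cal D}}
\newcommand{\V}{{\cal V}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cE}{{\cal E}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Rel}{{\rm Rel}}
\newcommand{\SC}{{\rm SC}}
\renewcommand{\Pr}{{\bf Pr}}

\begin{document}
\title{A Polynomial Tester for Degree-Structural Properties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A class of degree-$d$ polynomials over a finite field is $(d,k)$-structural if its members are those of the form $\Gamma(g_1,\ldots,g_k)$, where $\Gamma$ and the degree bounds on the $g_i$ come from a prescribed list. An example is the class of polynomials of rank at most $k$. Such classes are known to be testable, with a query complexity that depends on $k$ through the polynomial regularity lemma.

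For every fixed $d$, we give a non-adaptive distribution-free one-sided $\epsilon$-tester for every $(d,k)$-structural class with query complexity
$$k^{O(1)}+O\left(\frac1\epsilon\right).$$
The bound holds over every finite field and does not depend on its size. Some of these classes require $\Omega(k)$ queries.

The tester rests on the fact that a random projection to $k^{O(1)}$ variables preserves the structure of a polynomial exactly. By a related argument we then show that, over every field, a tensor of fixed order and partition rank $k$ has a subtensor of side $k^{O(1)}$ and partition rank exactly $k$. Subtensors of this size were known to exist only with a polynomial loss in the rank.
\end{abstract}

\section{Introduction}

Testing algebraic properties of functions began with the linearity test of Blum, Luby and Rubinfeld~\cite{BLR} and the low-degree tests of Rubinfeld and Sudan~\cite{RS}. Later work treated all finite fields~\cite{FS,AKKLR,KR} and general affine-invariant properties~\cite{BFHHL,HL,Yoshida}. Once a function is known to have low degree, one may ask whether it is built from a few simpler polynomials.

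Let $\F$ be a field with $q$ elements and fix $d\ge1$. The degree of a function $f:\F^n\to\F$ is the least degree of a polynomial that computes it. A {\it $k$-structure} is a function $\Gamma:\F^k\to\F$ together with integers $0\le d_1,\ldots,d_k\le d$. The function $f$ {\it has} this structure if there are $g_1,\ldots,g_k$ with $\deg g_i\le d_i$ and
$$f(x)=\Gamma(g_1(x),\ldots,g_k(x))\qquad\mbox{for all } x.$$
A {\it $(d,k)$-structural class} is specified by an arbitrary set of $k$-structures. It consists of all functions of degree at most $d$, in any number of variables, that have at least one of them.

Taking every $\Gamma$ and $d_i=d-1$ gives the polynomials of {\it rank} at most $k$~\cite{GT,KL}. Other examples, with $O(k)$ components, are the sums of $k$ products of two polynomials of lower degree (bounded {\it strength}), the sums of $k$ products of $d$ affine functions, and the polynomials of Waring rank at most $k$.

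\subsection{The Model}

A tester receives $\epsilon>0$, can query $f:\F^n\to\F$ at any point, and can draw points from a distribution $\D$ on $\F^n$. The function $f$ is {\it $\epsilon$-far} from a class $C$ with respect to (w.r.t.) $\D$ if $\Pr_{x\sim\D}[f(x)\ne g(x)]\ge\epsilon$ for every $g\in C$. An {\it $\epsilon$-tester} for $C$ accepts each member of $C$, and rejects each function that is $\epsilon$-far from $C$, with probability at least $2/3$.

The tester is {\it distribution-free} if it works for every unknown $\D$, and {\it one-sided} if it never rejects a member of $C$. It is {\it non-adaptive} if the points it queries do not depend on any value of $f$. Drawn points count as queries.

\subsection{Prior Results}

Bhattacharyya, Fischer, Hatami, Hatami and Lovett~\cite{BFHHL} introduced degree-structural properties. They proved that, over a fixed prime field, membership is determined by the restrictions to subspaces of bounded dimension, and that these properties are therefore testable. Their dimension comes from the polynomial regularity lemma, whose bounds are of Ackermann type (see also~\cite{Yoshida}). The algorithms that find decompositions~\cite{Bha,BHT} rely on the same lemma. Blatter, Draisma and Rupniewski~\cite{BDR} proved that, over a fixed finite field, every restriction-closed property of tensors is determined by restrictions of bounded size. Their proof gives no bound. To our knowledge, no tester with polynomial dependence on $k$ was known, even for rank or strength.

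Polynomial bounds are known if one allows a loss in the rank. An order-$d$ tensor is a $d$-linear form. Its {\it partition rank} is the least number of summands needed to write it as a sum of products of two multilinear forms on complementary nonempty sets of arguments. Karam~\cite{Karam} showed that large partition rank forces a bounded subtensor of large partition rank. He also recorded an example of Gowers in which no $k\times k\times k$ subtensor attains the rank $k$. Draisma and Karam~\cite{DK} found polynomials $F_d,G_d$ such that, over every field, partition rank at least $G_d(k)$ forces a subtensor of side $F_d(k)$ and partition rank at least $k$. They deduced a similar result for strength in zero or large characteristic. See~\cite{BC} for random restrictions, and~\cite[Proposition 2.11]{BD} for a qualitative statement about forms in infinitely many variables. A tester has to tell rank $k$ from rank $k+1$, so it cannot afford any loss.

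Our starting point is Bshouty's tester for sums of $k$ variables~\cite{Bshouty}. It tests linearity with a very small distance parameter, uses self-correction to query the nearest linear function, projects that function to $O(k^2)$ variables, and learns the projection exactly. A final consistency test, in the manner of Halevy and Kushilevitz~\cite{HK}, accounts for $\epsilon$ and $\D$. Bshouty and Haddad~\cite{BH} obtain an additive $1/\epsilon$ term for further classes, such as sparse polynomials. In those classes a function has few relevant variables. In ours, even a function of rank $2$ can depend on $n$ independent linear forms.

\subsection{Our Results}

Our main result is the following.

\begin{theorem}\label{T1} For every $d$ there is a constant $c_d$ such that every $(d,k)$-structural class, over every finite field, has a non-adaptive distribution-free one-sided $\epsilon$-tester with query complexity at most
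$$(k+1)^{c_d}+\frac{c_d}{\epsilon}.$$
\end{theorem}

It follows from a projection theorem.

\begin{theorem}\label{T2} For all $d,k\ge1$ there is $M\le (k+1)^{(2d)^{O(d)}}$ with the following property. Let $\F$ be a finite field, let $f:\F^n\to\F$ have degree at most $d$, and let $A:\F^M\to\F^n$ be a uniformly random linear map. With probability at least $31/32$, the functions $f$ and $f\circ A$ have exactly the same $k$-structures.
\end{theorem}

For example, whether an explicitly given $f$ has rank at most $k$ can be decided by computing $f\circ A$ and then searching exhaustively, which takes $q^{k^{O(1)}}$ steps for fixed $d$.

Our next result holds over infinite fields too, and uses only coordinate restrictions.

\begin{theorem}\label{T3} For every $d\ge2$ there is a constant $c_d$ such that the following hold.
\begin{enumerate}
\item Over every field, an order-$d$ tensor of partition rank $k$ has a subtensor with all sides at most $(k+1)^{c_d}$ and partition rank $k$.
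\item In characteristic $0$ or greater than $d$, let a homogeneous polynomial of degree $d$ have strength $k$, that is, let $k$ be the least number of products of two homogeneous polynomials of positive degree that sum to it. Then all but $(k+1)^{c_d}$ of its variables can be set to zero without changing the strength.
\end{enumerate}
\end{theorem}

The dependence on $k$ in Theorem~\ref{T1} cannot be less than polynomial.

\begin{theorem}\label{T4} Over every finite field there is a $(2,2k)$-structural class for which, when $n$ is large, every $1/4$-tester makes more than $k-3$ queries. This holds even for adaptive two-sided testers under the uniform distribution.
\end{theorem}

We do not determine the best exponents, and ours are probably far from them. The degree bound on $f$ is part of our definition. Every property considered in~\cite{BFHHL} has some degree bound, but when that bound grows with $k$ our estimate is not polynomial in $k$. This is unavoidable in general: testing whether $f:\F_2^n\to\F_2$ is a function of $k$ linear forms takes $\Omega(2^{k/2})$ queries~\cite{GOSSW}. Figure~\ref{Table} compares the results.

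\begin{figure}[h!]
\begin{center}
\begin{tabular}{|l|l|l|c|}
\hline
Problem ($d$ fixed) & Field & Bound & Reference\\ \hline\hline
Testing, upper & Fixed prime & Regularity-type in $k$ & \cite{BFHHL}\\ \hline
Testing, upper & Any finite & $k^{O(1)}+O(1/\epsilon)$ & Theorem~\ref{T1}\\ \hline
Testing, lower & Any finite & $\Omega(k)$ & Theorem~\ref{T4}\\ \hline\hline
Restriction of rank $k$ & Fixed finite & Finite, not explicit & \cite{BDR}\\ \hline
Subtensor of rank $k^{\Omega(1)}$ & Any & Side $k^{O(1)}$ & \cite{DK}\\ \hline
Subtensor of rank $k$ & Any & Side $k^{O(1)}$ & Theorem~\ref{T3}\\ \hline
\end{tabular}
\end{center}
\caption{Testing structural classes, and restricting a tensor of partition rank $k$.}\label{Table}
\end{figure}

\section{Overview of the Tester and the Proofs}

\subsection{The Tester}

The three stages are those of~\cite{Bshouty}. Stage 1 checks that $f$ is so close to a polynomial $g$ of degree at most $d$ that $k^{O(1)}$ self-corrections are all likely to be right. Stage 2 replaces each variable of $g$ by a random linear form in $M$ new variables and interpolates the result. Stage 3 compares $f$ with $g$ on points drawn from $\D$.

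In~\cite{Bshouty} the projection preserves the answer because $k$ variables rarely collide in $O(k^2)$ bins. Here we need Theorem~\ref{T2}, and most of the work goes into its proof.

\subsection{The Projection Theorem}

We regard $f=\Gamma(z_1,\ldots,z_k)$ as a constraint on unknown polynomials $z_i$, and we induct on their maximum degree $e$. Fix a subspace $U$ of dimension $k^{O(1)}$. The differences $z(x+u)-z(x)$, $u\in U$, are described by $k^{O(1)}$ polynomials of degree at most $e-1$. These become the new unknowns.

Let $S$ be the set of values of $(f,z)$. We show that, for a random $U$, {\it every} coset $x+U$ attains every value in $S$. The differences determine the set of values on $x+U$ up to a translation by $z(x)$. Hence they determine $z(x)$ modulo the group of translations that preserve $S$, and these translations do not affect the constraint.

The new unknowns must satisfy the condition that the values recovered in this way come from a polynomial. This condition can be checked on subspaces of constant dimension, so we allow such constraints from the start. Each of the $d$ steps increases the number of unknowns polynomially. No regularization is needed.

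The idea of shifting by a fixed subspace and solving for the part of highest degree is from Draisma's work on polynomial functors~\cite{Draisma}. Computing a polynomial from its derivatives is also central to~\cite{BV,GT,KL}. Here we eliminate all the unknowns of highest degree in one step, with no error, and this is what gives a polynomial bound.

\subsection{Subtensors}

Over an arbitrary field, the set $S$ is replaced by the space of low-degree relations among the polynomials, and $z(x)$ is recovered by linear algebra. Removing unknowns by means of derivations is similar to an argument in~\cite{ESS}. To obtain a coordinate restriction, we take the shifts inside a growing set of coordinates and stop when the space of relations stops changing.

\section{The Tester for Structural Classes}

In this section we derive Theorem~\ref{T1} from Theorem~\ref{T2}.

\subsection{Notations}

Let $[n]=\{1,\ldots,n\}$. All vector spaces are finite-dimensional. For a vector space $V$ over $\F$, let $P_e(V)$ be the space of functions $V\to\F$ of degree at most $e$, and let $\Hom(\ell,V)$ be the space of linear maps $\F^\ell\to V$. Note that $\dim P_e(\F^\ell)\le(\ell+1)^e$. Random elements of finite sets are uniform.

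The {\it difference} of $g$ in direction $h$ is $D_hg(x)=g(x+h)-g(x)$. It lowers the degree, so any $e+1$ differences annihilate $P_e(V)$.

We use three known results.
\begin{description}
\item[Fact 1] (\cite{RS,FS} for $q$ large compared with $d$, and~\cite{AKKLR,KR} otherwise). Over every finite field, $P_d(\F^n)$ has a non-adaptive one-sided $\epsilon$-tester under the uniform distribution with $O(1/\epsilon)$ queries. The constant depends only on $d$.
\item[Fact 2] (Warning~\cite{Warning}). If polynomials over $\F$ whose degrees sum to at most $\Delta$ have a common zero, then a random point is a common zero with probability at least $q^{-\Delta}$.
\item[Fact 3] (Kaufman and Ron~\cite{KR}). Let $p$ be the characteristic of $\F$. A function of degree $\Delta\ge1$ has degree $\Delta$ on some affine subspace of dimension at most $\lceil\Delta/(q-q/p)\rceil\le\lceil2\Delta/q\rceil$.
\end{description}

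\subsection{The Tester}

Let $C$ be a $(d,k)$-structural class, let $M$ be as in Theorem~\ref{T2}, and let $Q=\dim P_d(\F^M)$. Fix points $a^{(1)},\ldots,a^{(Q)}\in\F^M$ such that evaluation at them is a bijection $P_d(\F^M)\to\F^Q$. The self-corrector draws fresh random $h_1,\ldots,h_{d+1}\in\F^n$ and returns
$$\SC(x)=\sum_{\emptyset\ne J\subseteq[d+1]}(-1)^{|J|+1}f\Big(x+\sum_{j\in J}h_j\Big).$$
The tester appears in Figure~\ref{Alg}.

\begin{figure}[h!]
\begin{center}
\fbox{\begin{minipage}{0.88\textwidth}
{\bf Test-Structure$_C$}\\[4pt]
{\bf Stage 1. Degree test}\\
1. Run the tester of Fact 1 with $\epsilon'=1/(2^{d+5}Q)$. If it rejects, reject.\\[4pt]
{\bf Stage 2. Projecting and learning}\\
2. Draw a random $A\in\Hom(M,\F^n)$.\\
3. Find $F\in P_d(\F^M)$ with $F(a^{(i)})=\SC(Aa^{(i)})$ for all $i\in[Q]$.\\
4. If $F\notin C$, reject.\\[4pt]
{\bf Stage 3. Comparison under $\D$}\\
5. Draw $\lceil4/\epsilon\rceil$ points from $\D$. If $f(x)\ne\SC(x)$ at one of them, reject.\\
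6. Accept.
\end{minipage}}
\end{center}
\caption{The tester for a $(d,k)$-structural class $C$.}\label{Alg}
\end{figure}

\subsection{Correctness of the Tester}

\begin{proof}[Proof of Theorem~\ref{T1}]
No query point depends on a value of $f$. The first two stages use $O(Q)$ queries and the third uses $O(1/\epsilon)$, with constants that depend only on $d$. Also $Q\le(M+1)^d$.

\medskip\noindent{\bf Completeness}: Let $f\in C$. Stage 1 does not reject. Since $d+1$ differences annihilate $f$, we always have $\SC(x)=f(x)$. So $F=f\circ A$, which is in $C$, and Stage 3 finds no disagreement.

\medskip\noindent{\bf Soundness}: Let $f$ be $\epsilon$-far from $C$ w.r.t.\ $\D$. If $f$ is $\epsilon'$-far from $P_d(\F^n)$ w.r.t.\ the uniform distribution, Stage 1 rejects with probability at least $2/3$. Otherwise some $g\in P_d(\F^n)$ is within $\epsilon'$ of $f$. Each point queried by the self-corrector is uniform, so for every $x$,
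$$\Pr[\SC(x)\ne g(x)]\le2^{d+1}\epsilon'=\frac1{16Q}.$$
There are two cases.
\begin{description}
\item[Case 1]: $g\notin C$. We have $F=g\circ A$ with probability at least $15/16$. By Theorem~\ref{T2}, $g\circ A\notin C$ with probability at least $31/32$. So Stage 2 rejects with probability greater than $2/3$.
\item[Case 2]: $g\in C$. Then $\Pr_\D[f(x)\ne g(x)]\ge\epsilon$, so each point of Stage 3 causes rejection with probability at least $\epsilon/2$. The probability that none does is at most $(1-\epsilon/2)^{4/\epsilon}<1/3$.\qedhere
\end{description}
\end{proof}

\section{The Projection Theorem}

In this section we prove Theorem~\ref{T2}.

\subsection{Views}

Let $w:V\to\F^s$ have components in $P_d(V)$. An {\it $\ell$-view} of $w$ is a function $w\circ X$ with $X\in\Hom(\ell,V)$. Write its components as polynomials with all exponents less than $q$. The view is then specified by at most $s(\ell+1)^d$ coefficients, and each coefficient is a polynomial of degree at most $d$ in the entries of $X$.

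A linear map $A$ into $V$ is {\it $\ell$-complete} for $w$ if every $\ell$-view of $w$ is an $\ell$-view of $w\circ A$. Such a map is also $\ell'$-complete for all $\ell'\le\ell$. Define
$$M(s,\ell)=2\ell+(2d+1)s(\ell+1)^d+5.$$
We will use that a random linear map $\F^j\to\F^m$ fails to be injective with probability at most $q^{j-m}$.

\begin{lemma}\label{sample} If $M\ge M(s,\ell)$, then a random $A\in\Hom(M,V)$ is $\ell$-complete for $w$ with probability at least $31/32$.
\end{lemma}
\begin{proof}
Let $N=s(\ell+1)^d$ and fix an $\ell$-view $v$ of $w$. By Fact 2, $\rho:=\Pr_X[w\circ X=v]\ge q^{-dN}$. Let $\rho_A=\Pr_T[w\circ AT=v]$, where $T\in\Hom(\ell,\F^M)$. If $(T,T'):\F^{2\ell}\to\F^M$ is injective, then $AT$ and $AT'$ are independent and uniform. Expanding the square therefore gives ${\bf E}_A(\rho_A-\rho)^2\le q^{2\ell-M}$, and so
$$\Pr_A[\rho_A=0]\le q^{2\ell-M+2dN}.$$
There are at most $q^N$ views. By the union bound, $A$ fails with probability at most $q^{-5}$.
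\end{proof}

A sufficiently complete map shows all the views on each of its cosets.

\begin{lemma}\label{coset} Let $N=s(r+1)^d$ and $\ell=r(2dN+1)$. If $u\in\Hom(t,V)$ is $\ell$-complete for $w$, then for every $X\in\Hom(r,V)$ the set
$$\{w\circ(X+uH)\ :\ H\in\Hom(r,\F^t)\}$$
is the set of all $r$-views of $w$.
\end{lemma}
\begin{proof}
Fix an $r$-view $v$, and let $I:\Hom(r,V)\to\F$ be the indicator of $w\circ X=v$. It is a product of at most $N$ functions $1-\phi^{q-1}$ with $\deg\phi\le d$. So its degree $\Delta$ is at most $(q-1)dN$. If $\Delta=0$ then $I\equiv1$ and we are done. Assume $\Delta\ge1$.

By Fact 3, there are $X_0,\ldots,X_j$ with $j\le2dN$ such that $\lambda\mapsto I(X_0+\sum_{i\ge1}\lambda_iX_i)$ has degree $\Delta$. Let $Y=(X_0,\ldots,X_j)\in\Hom(r(j+1),V)$ and $K_\lambda\sigma=(\sigma,\lambda_1\sigma,\ldots,\lambda_j\sigma)$. Then $X_0+\sum_i\lambda_iX_i=YK_\lambda$. By completeness, $w\circ Y=w\circ uT$ for some linear $T$, and hence $I(YK_\lambda)=I(uTK_\lambda)$. Since $TK_\lambda$ is affine in $\lambda$, the function $H\mapsto I(uH)$ has degree $\Delta$.

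For any $X$, the function $H\mapsto I(X+uH)-I(uH)=(D_XI)(uH)$ has degree less than $\Delta$. So $H\mapsto I(X+uH)$ has degree $\Delta$, and in particular is not identically zero.
\end{proof}

We also need the following standard identity. For $J\subseteq[n]$, let $\pi_J$ set the coordinates outside $J$ to zero.

\begin{lemma}\label{mobius} Let $G$ and $G'$ be abelian groups, and let $\gamma:G^n\to G'$ be annihilated by any $e+1$ differences. Then $\gamma=\sum_{|J|\le e}\mu_J\,(\gamma\circ\pi_J)$ for some integers $\mu_J$.
\end{lemma}
\begin{proof}
By inclusion and exclusion, $\gamma(x)=\sum_{I\subseteq[n]}\sum_{J\subseteq I}(-1)^{|I\setminus J|}\gamma(\pi_Jx)$. The inner sum is the value at $0$ of the iterated difference of $\gamma$ in the directions $\pi_{\{i\}}x$, $i\in I$. It vanishes when $|I|>e$.
\end{proof}

\subsection{Systems}

A {\it system} $\Sigma$ on $V$ consists of
\begin{itemize}
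\item a {\it known part} $y:V\to\F^a$ with components in $P_d(V)$;
\item degree bounds ${\bf d}=(d_1,\ldots,d_c)$, each at most $d$;
\item an {\it arity} $r\ge1$ and an arbitrary set $R$ of functions $\F^r\to\F^a\times\F^c$.
\end{itemize}
Put $P_{\bf d}(V)=P_{d_1}(V)\times\cdots\times P_{d_c}(V)$. A {\it solution} is a $z\in P_{\bf d}(V)$ such that all $r$-views of $(y,z)$ lie in $R$. The {\it size} of $\Sigma$ is $a+c$ and its {\it degree} is $\max_id_i$.

For a linear map $A$ into $V$, the system $\Sigma\circ A$ is obtained by replacing $y$ with $y\circ A$. If $z$ solves $\Sigma$, then $z\circ A$ solves $\Sigma\circ A$. Our goal is a converse.

\begin{lemma}\label{local} For all $s,r\ge1$ and $0\le e\le d$ there is $m\le(s+r+d)^{(2d)^{O(d)}}$, independent of $\F$, with the following property. Let $\Sigma$ be a system on $V$ of size at most $s$, arity $r$ and degree at most $e$. If $\Sigma\circ A$ is solvable for every $A\in\Hom(m,V)$, then $\Sigma$ is solvable.
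\end{lemma}

\subsection{Lowering the Degree}

Let $\Sigma$ have size at most $s$ and degree at most $e$, where $e\ge1$. Let $u\in\Hom(t,V)$. Every $g\in P_j(V)$ has a unique expansion
\begin{equation}\label{shift}
g(x+u\tau)=\sum_\alpha\tau^\alpha g_\alpha(x),\qquad\tau\in\F^t,
\end{equation}
where $\alpha\in\{0,\ldots,q-1\}^t$ and $|\alpha|:=\sum_i\alpha_i\le j$. Here $g_\alpha\in P_{j-|\alpha|}(V)$ and $g_0=g$.

We define the {\it derived system} $\Sigma_u$ on $V$. Its known part is $y'=(y_{i,\alpha})_{i\in[a],\,|\alpha|\le d}$, given by (\ref{shift}). Its unknowns are a constant vector $b\in\F^c$ and, for each $i\in[c]$ and $1\le|\alpha|\le d_i$, a function $z'_{i,\alpha}$ of degree at most $d_i-|\alpha|$. Write $y_\alpha$ and $z'_\alpha$ for the vectors indexed by $i$, with $z'_{i,\alpha}=0$ when $|\alpha|>d_i$.

For $X\in\Hom(r,V)$, let $\V(X)$ be the set of the functions
\begin{equation}\label{VX}
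\sigma\mapsto\Big(\sum_\alpha(H\sigma)^\alpha y_\alpha(X\sigma),\ \sum_{\alpha\ne0}(H\sigma)^\alpha z'_\alpha(X\sigma)\Big),\qquad H\in\Hom(r,\F^t).
\end{equation}
Let $L$ be the additive group of all functions $\F^r\to\F^c$. For $v\in L$ and a set $\V$ of functions $\F^r\to\F^a\times\F^c$, let $\V+v$ be the set obtained by adding $v$ to the second component of each member. Put
$$S=\V(0)+b,$$
where $b$ is regarded as a constant function.

The arity of $\Sigma_u$ is $r'=(e+2)r$. Its constraint at $B\in\Hom(r',V)$ is the following.
\begin{enumerate}
\item[(i)] $S\subseteq R$.
\item[(ii)] There is $h_B\in P_{\bf d}(\F^{r'})$ such that $\V(BT)+h_B\circ T=S$ for all $T\in\Hom(r,\F^{r'})$.
\end{enumerate}
By (\ref{VX}), the sets $\V(BT)$, including $\V(0)$, are determined by the view $(y',z')\circ B$. So (i) and (ii) say that $(y',z',b)\circ B$ lies in a set $R'$, and this set does not depend on $V$, $y$ or $u$. Thus $\Sigma_u$ is a system. It has degree at most $e-1$ and size at most $s'=2s(t+1)^d$.

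For linear maps $A:W\to V$ and $u:\F^t\to W$, uniqueness in (\ref{shift}) gives
\begin{equation}\label{commute}
(\Sigma\circ A)_u=\Sigma_{Au}\circ A.
\end{equation}

\begin{lemma}\label{down} Let $z$ solve $\Sigma$, and let $u$ be $\ell$-complete for $(y,z)$, with $\ell$ as in Lemma~\ref{coset}. Then $\Sigma_u$ is solvable.
\end{lemma}
\begin{proof}
Let $z'_{i,\alpha}$ be the coefficients of $z_i$ in (\ref{shift}), and let $b=z(0)$. For every $X$,
$$\V(X)+z\circ X=\{(y,z)\circ(X+uH):H\in\Hom(r,\F^t)\}.$$
By Lemma~\ref{coset}, this is the set of all $r$-views of $(y,z)$. Taking $X=0$ shows that this set is $S$. So (i) holds, and (ii) holds with $h_B=z\circ B$.
\end{proof}

\begin{lemma}\label{up} For every $u$, if $\Sigma_u$ is solvable then $\Sigma$ is solvable.
\end{lemma}
\begin{proof}
Fix a solution $(z',b)$ of $\Sigma_u$. Let $\Lambda=\{v\in L:S+v=S\}$, a subgroup of $L$. For $X\in\Hom(r,V)$ put
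$$\gamma(X)=\{v\in L:\V(X)+v=S\}.$$
Every $X$ is of the form $BT$, so $\gamma(X)$ is nonempty by (ii). It is therefore a coset of $\Lambda$. Thus $\gamma$ is a map into $L/\Lambda$, and for every $B$ and $T$,
\begin{equation}\label{gamma}
\gamma(BT)=h_B\circ T+\Lambda.
\end{equation}

Since $r'=(e+2)r$, any $e+2$ elements of $\Hom(r,V)$ can be written as $BT_0,\ldots,BT_{e+1}$ with a common $B$. For each $\sigma$, the components of $h_B(T\sigma)$ have degree at most $e$ in $T$. By (\ref{gamma}), any $e+1$ differences annihilate $\gamma$.

Identify $V$ with $\F^n$ and apply Lemma~\ref{mobius} to the $n$ rows of $X$. We get
$$\gamma(X)=\sum_{|J|\le e}\mu_J\,\gamma(\pi_JX).$$
For $|J|\le e$, the projection $\pi_J$ of $V$ has rank at most $r'$. So $\pi_J=B_JC_J$ for linear maps $C_J:V\to\F^{r'}$ and $B_J:\F^{r'}\to V$. Let $z_J=h_{B_J}\circ C_J\in P_{\bf d}(V)$. By (\ref{gamma}), $\gamma(\pi_JX)=z_J\circ X+\Lambda$. Hence
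$$z=\sum_{|J|\le e}\mu_Jz_J\in P_{\bf d}(V)$$
satisfies $z\circ X\in\gamma(X)$ for every $X$.

Taking $H=0$ in (\ref{VX}) shows that $(y\circ X,0)\in\V(X)$. Therefore $(y,z)\circ X\in\V(X)+z\circ X=S\subseteq R$, and $z$ solves $\Sigma$.
\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Lemma~\ref{local}]
We induct on $e$. For $e=0$ let $m=M(s,r)$. By Lemma~\ref{sample}, some $A\in\Hom(m,V)$ is $r$-complete for $y$. A solution of $\Sigma\circ A$ is a constant vector, and the same vector solves $\Sigma$.

Let $e\ge1$. Take $\ell$ from Lemma~\ref{coset} and $t=M(s,\ell)$. Let $m'$ be given by the induction hypothesis for $s'$, $r'$ and $e-1$. Put
$$M'=M(s',m'),\qquad m=t+M'+5.$$
For each $A\in\Hom(m,V)$ fix a solution $z_A$ of $\Sigma\circ A$. Draw $A\in\Hom(m,V)$, $u\in\Hom(t,\F^m)$ and $B\in\Hom(M',\F^m)$ independently, and consider three events.
\begin{enumerate}
\item $u$ is $\ell$-complete for $(y\circ A,z_A)$.
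\item The map $(u,B):\F^{t+M'}\to\F^m$ is injective.
\item $AB$ is $m'$-complete for the known part of $\Sigma_{Au}$.
\end{enumerate}
The first fails with probability at most $1/32$, by Lemma~\ref{sample} with $A$ fixed. The second fails with probability at most $q^{-5}\le1/32$. For any fixed injective $(u,B)$, the maps $Au$ and $AB$ are independent and uniform. So, given the second event, the third fails with probability at most $1/32$, again by Lemma~\ref{sample}. Fix an outcome in which all three hold.

By the first event, Lemma~\ref{down} and (\ref{commute}), the system $\Sigma_{Au}\circ A$ is solvable. Hence $\Sigma_{Au}\circ ABT$ is solvable for every $T\in\Hom(m',\F^{M'})$. By the third event, every system $\Sigma_{Au}\circ X$ with $X\in\Hom(m',V)$ is one of these. By the induction hypothesis $\Sigma_{Au}$ is solvable, and by Lemma~\ref{up} so is $\Sigma$.

It remains to bound $m$. Put $\kappa=s+r+d$ and $\kappa'=s'+r'+d$. Then $\ell\le\kappa^{O(d)}$, $t\le\kappa^{O(d^2)}$ and $\kappa'\le\kappa^{O(d^3)}$. Also $m\le(\kappa'm')^{O(d)}$. There are at most $d$ steps, so $m\le\kappa^{(2d)^{O(d)}}$.
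\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $m$ be given by Lemma~\ref{local} for $s=k+1$, $r=1$ and $e=d$, and let $M=M(1,m)$. By Lemma~\ref{sample}, $A$ is $m$-complete for $f$ with probability at least $31/32$. Assume that it is.

Every structure of $f$ is a structure of $f\circ A$. Conversely, suppose $f\circ A$ has the structure $(\Gamma;d_1,\ldots,d_k)$. Let $\Sigma$ be the system of arity $1$ with known part $f$, degree bounds $d_1,\ldots,d_k$, and constraint $R=\{(v,v'):v=\Gamma\circ v'\}$. Its solutions are exactly the decompositions of $f$ with this structure. For each $X\in\Hom(m,\F^n)$ we have $f\circ X=f\circ AT$ for some $T$, so $\Sigma\circ X$ is solvable. By Lemma~\ref{local}, $\Sigma$ is solvable.
\end{proof}

\section{Subtensors over Arbitrary Fields}

In this section we prove Theorem~\ref{T3}. Polynomials are now formal polynomials over a field $K$.

\subsection{Faithful Sets}

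Divide the variables $x_1,\ldots,x_n$ into blocks. The {\it multidegree} of a monomial lists its degree in each block. Fix a multidegree $D$ with positive entries that sum to $d$, and assume that the characteristic of $K$ is zero or exceeds every entry of $D$. For tensors we will take $D=(1,\ldots,1)$, for which this assumption always holds. For strength we will take one block and $D=(d)$.

A {\it form} is a multihomogeneous polynomial, possibly zero, with a prescribed nonzero multidegree that is at most $D$ in each entry. For $S\subseteq[n]$, let $g|_S$ be $g$ with the variables outside $S$ set to zero.

A {\it problem} of size $s=a+c$ consists of known forms $y=(y_1,\ldots,y_a)$ and multidegrees for unknown forms $z=(z_1,\ldots,z_c)$. Its {\it degree} $e$ is the largest total degree of an unknown, with $e=0$ if there are no unknowns. Introduce symbols $Y_i,Z_i$ with the corresponding multidegrees, and let $\cA$ be the span of the monomials in these symbols of multidegree at most $D$. Then $\dim\cA\le N:=(s+1)^d$. For $w=(y,z)$ let
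$$\Rel(w)=\{E\in\cA:E(w)=0\}.$$
This space is spanned by its multihomogeneous elements.

A set $\cE\subseteq\cA$ is {\it solvable on $S$} if $\cE\subseteq\Rel(y|_S,z)$ for some forms $z$ in the variables of $S$. The set $S$ is {\it faithful} if every $\cE$ that is solvable on $S$ is solvable on $[n]$. Supersets of faithful sets are faithful.

\begin{lemma}\label{faithful} Every problem of size at most $s$ has a faithful set of size at most $(s+1)^{c_d}$, where $c_d$ depends only on $d$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T3} from Lemma~\ref{faithful}]
Let the tensor $y$ have partition rank $k$. For each nonempty proper $I\subset[d]$, take $k$ unknowns $Z_{I,1},\ldots,Z_{I,k}$ that are multilinear in the blocks of $I$. The size is at most $2^dk+1$. Let $S$ be a small faithful set, and let $j\le k$ be the partition rank of $y|_S$. Then an equation
$$Y-\sum_{i=1}^jZ_{I_i,i}\,Z_{[d]\setminus I_i,\,i}$$
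is solvable on $S$, and hence on $[n]$. So $j=k$. For strength, argue in the same way with $2k$ unknowns of each degree $1,\ldots,d-1$.
\end{proof}

\subsection{Lowering the Degree}

Let $e\ge1$ and $v_1,\ldots,v_t\in K^n$. For each block $\beta$ and each $i\in[t]$, take a new variable $\tau_{\beta,i}$ with the multidegree of the variables in $\beta$. Let $u(\tau)$ be the vector whose $j$th coordinate, for $j$ in block $\beta$, is $\sum_i\tau_{\beta,i}v_{i,j}$. Each $v_i$ is a value of $u$. For a form $g$ write
$$g(x+u(\tau))=\sum_\alpha\tau^\alpha g_\alpha(x).$$
Each $g_\alpha$ is multihomogeneous, of multidegree $\deg g-\deg\tau^\alpha$, and $g_0=g$.

The {\it derived problem} of $u$ has as known forms $y'$ all the $y_{i,\alpha}$ of nonzero multidegree. It has one unknown $z'_{i,\alpha}$ for each pair $(i,\alpha)$ such that $z_{i,\alpha}$ would have total degree between $1$ and $e-1$. Its size is at most $s(dt+1)^d$ and its degree is at most $e-1$.

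\begin{lemma}\label{elim} Let $W\subseteq[n]$ contain the supports of $v_1,\ldots,v_t$ and be faithful for the derived problem of $u$. Let $w=(y|_W,z)$, where $z$ uses only the variables of $W$. If $\Rel(w\circ u)=\Rel(w)$, then $\Rel(w)$ is solvable on $[n]$.
\end{lemma}
\begin{proof}
Call an unknown of total degree $e$ a {\it top} unknown. For a vector $\lambda$ indexed by the top unknowns of one multidegree, put $\partial_\lambda=\sum_i\lambda_i\,\partial/\partial Z_i$.

Suppose first that $\partial_\lambda\Rel(w)\subseteq\Rel(w)$ for some $\lambda\ne0$. After an invertible linear change of those unknowns, $\partial_\lambda=\partial/\partial Z_1$. The exponent of $Z_1$ in any $E\in\cA$ is at most the largest entry of $D$. So Taylor's formula is valid, and for $E\in\Rel(w)$,
$$E|_{Z_1=0}=\sum_j\frac{(-Z_1)^j}{j!}\,\partial_\lambda^jE\in\Rel(w).$$
Let $w^-$ be $w$ with $z_1$ deleted. We still have $\Rel(w^-\circ u)=\Rel(w^-)$. Any solution of $\Rel(w^-)$ on $[n]$, extended by $z_1=0$, solves $\Rel(w)$. So we may delete $z_1$, leaving its derived unknowns unused. Repeating this, we may assume that
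\begin{equation}\label{rigid}
\partial_\lambda\Rel(w)\subseteq\Rel(w)\quad\mbox{only for }\lambda=0.
\end{equation}

Let $z'$ consist of the actual coefficients $z_{i,\alpha}$. Since $u$ is supported in $W$, the coefficients of $y|_W$ are $y'|_W$. Fix a multidegree $\mu$ of total degree $e$. For $E\in\Rel(w)$, expand the identity $E(w(x+u(\tau)))=0$ and keep the part of multidegree $\mu$ in $x$. If a product in this part contains a top form $z_i(x)$, then $\deg z_i=\mu$ and its other factors do not involve $x$. Therefore
$$\sum_{i:\ \deg z_i=\mu}\frac{\partial E}{\partial Z_i}\big(w(u(\tau))\big)\,z_i(x)=\Psi_E(\tau;\,y'|_W,z'),$$
where $\Psi_E$ is a polynomial that has multidegree $\mu$ in the symbols $Y',Z'$ of the derived problem.

Compare the coefficients of all monomials in $\tau$, for all $E\in\Rel(w)$. This gives linear equations for the $z_i$ of multidegree $\mu$, with a coefficient matrix over $K$. If $\lambda$ is in the kernel of this matrix, then $\partial_\lambda E\in\Rel(w\circ u)=\Rel(w)$ for every $E\in\Rel(w)$. By (\ref{rigid}), $\lambda=0$. Hence we can solve the equations, and each top form is
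$$z_i=\Phi_i(y'|_W,z')$$
for a polynomial $\Phi_i$ in $Y',Z'$ of the same multidegree as $z_i$. For the other unknowns this holds with $\Phi_i=Z'_{i,0}$.

Now let
$$\cE'=\{E(Y'_{1,0},\ldots,Y'_{a,0},\Phi(Y',Z')):E\in\Rel(w)\}.$$
The forms $z'$ solve $\cE'$ on $W$. Since $W$ is faithful, $\cE'$ has a solution $\tilde z'$ on $[n]$. Then $\Phi(y',\tilde z')$ solves $\Rel(w)$ on $[n]$.
\end{proof}

Fix a set $\Omega\subseteq K$ whose size is one more than the largest entry of $D$, and let $t=2^{d+2}N(N+1)$.

\begin{lemma}\label{points} Let $w$ be a tuple of at most $s$ forms and let $S\subseteq[n]$. Draw $v_1,\ldots,v_t$ independently from $\Omega^S$, with zeros outside $S$. Then $\Rel(w\circ u)=\Rel(w|_S)$ with probability at least $1-1/(4(N+1))$.
\end{lemma}
\begin{proof}
If $E\notin\Rel(w|_S)$, then $E(w|_S)$ is a nonzero polynomial of total degree at most $d$ whose individual degrees are less than $|\Omega|$. Let $\prod_jx_j^{a_j}$ be its lexicographically leading monomial. By the usual induction on the variables, the polynomial is nonzero at a random point of $\Omega^S$ with probability at least
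$$\prod_j\Big(1-\frac{a_j}{|\Omega|}\Big)\ge\prod_j\frac1{a_j+1}\ge2^{-d}.$$
Consider the space of those $E\in\cA$ for which $E(w)$ vanishes at all the points drawn so far. Until it equals $\Rel(w|_S)$, each new point lowers its dimension with probability at least $2^{-d}$. The expected number of points needed is at most $2^dN$. After $t$ points the space contains $\Rel(w\circ u)$, which contains $\Rel(w|_S)$. Markov's inequality finishes the proof.
\end{proof}

\subsection{The Induction}

\begin{proof}[Proof of Lemma~\ref{faithful}]
We induct on $e$. If $e=0$, start with $S=\emptyset$. As long as some $E$ lies in $\Rel(y|_S)\setminus\Rel(y)$, add to $S$ the variables of one monomial of $E(y)$. Each step adds at most $d$ variables and lowers $\dim\Rel(y|_S)$. We end with a faithful set of size at most $dN$.

Let $e\ge1$, and let $m'\ge1$ be the bound that the induction hypothesis gives for derived problems. Take a faithful set of minimum size and discard all the other variables. Now no proper subset of $[n]$ is faithful. We claim that $n<2(N+1)m'$. Since there are at most $d$ steps and each increases the size polynomially, this proves the lemma.

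Suppose $n\ge2(N+1)m'$. For each $i\in[n]$, choose a set $\cE_i$ that is not solvable on $[n]$ but has a solution $z^{(i)}$ on $[n]\setminus\{i\}$. Put $w^{(i)}=(y,z^{(i)})$.

Build a random chain $\emptyset=S_0\subseteq\cdots\subseteq S_{N+1}$ as follows. Given $S_j$, draw $t$ points from $\Omega^{S_j}$ and let $u_j$ be the resulting map. Obtain $S_{j+1}$ by adding to $S_j$ a faithful set, of size at most $m'$, for the derived problem of $u_j$. Draw $i\in[n]$ independently of the chain.

Since $|S_{N+1}|\le(N+1)m'$, we have $i\in S_{N+1}$ with probability at most $1/2$. By Lemma~\ref{points} and the union bound, with probability at least $3/4$,
$$\Rel(w^{(i)}\circ u_j)=\Rel(w^{(i)}|_{S_j})\qquad\mbox{for all }0\le j\le N.$$
Fix an outcome in which these equalities hold and $i\notin S_{N+1}$.

The $N+2$ spaces $\Rel(w^{(i)}|_{S_j})$ are nested and have dimension at most $N$. So two consecutive ones are equal, say those for $j$ and $j+1$. Lemma~\ref{elim} applies with $W=S_{j+1}$, $u=u_j$ and $w=w^{(i)}|_W$. It shows that $\Rel(w)$ is solvable on $[n]$. Since $i\notin W$, we have $\cE_i\subseteq\Rel(w)$. This contradicts the choice of $\cE_i$.
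\end{proof}

\section{Lower Bound}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $C$ be the class of the functions $\sum_{i=1}^kg_ih_i$ with $g_i,h_i\in P_1(\F^n)$. Let $f_1$ be such a sum with independent random $g_i$ and $h_i$, and let $f_0$ be a random element of $P_2(\F^n)$. We have $|C|\le q^{2k(n+1)}$ and $|P_2(\F^n)|\ge q^{n(n-1)/2}$, and distinct elements of $P_2(\F^n)$ differ on at least a quarter of the points. So, for large $n$, $f_0$ is $1/4$-far from $C$ with probability at least $0.9$.

Fix at most $k-3$ points. The evaluations at them span a space of at most $q^{k-3}$ linear functionals on $P_2(\F^n)$. Let $\phi$ be a nonzero one. Products of two affine functions span $P_2(\F^n)$, so the affine $g$ with $\phi(gh)=0$ for all affine $h$ form a proper subspace. All of $g_1,\ldots,g_k$ lie in it with probability at most $q^{-k}$.

Thus, with probability at least $7/8$ over the $g_i$, no nonzero $\phi$ vanishes on $\sum_ig_iP_1(\F^n)$. For such $g_i$, the values of $f_1$ at the chosen points have the same distribution as those of $f_0$. It follows that each leaf of a decision tree of depth at most $k-3$ is at least $7/8$ times as likely under $f_1$ as under $f_0$. A tester with at most $k-3$ queries would therefore reject $f_1$ with probability at least $(7/8)(0.9)(2/3)>1/3$, a contradiction.
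\end{proof}

\end{document}
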